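\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ls}{\lesssim}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\m}{\mathfrak m}
\newcommand{\Cau}{\mathcal C}
\newcommand{\Fl}{\mathcal F}

\begin{document}
\title[The Lenard--Balescu equation for large isotropic data]{The Lenard--Balescu equation with Coulomb interaction:\\ global regularity and relaxation for large isotropic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the spatially homogeneous Lenard--Balescu equation in $\R^3$ with Coulomb interaction, with the full self-consistent dielectric function and no cutoff at small wave numbers. We prove that isotropic data of arbitrary size give rise to global smooth solutions, and that these converge to the Maxwellian with the same mass and energy. The data need only be bounded, have six moments, and satisfy a condition that excludes gaps in the distribution of speeds. For regular data with Gaussian, stretched exponential or power tails, the solution is also unique in a natural class.

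The collision kernel is unbounded, and it is largest where the distribution is smallest. We control it by a maximum principle for the ratio of the tail mass to the density, while dynamical screening prevents concentration. An exact identity for the same ratio bounds the sixth moment by $(t\log t)^{4/3}$. This is just enough for the entropy dissipation to exclude a loss of energy to infinite velocities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the \textbf{Lenard--Balescu equation} \cite{Bal,Len} for the velocity distribution $F:[0,\infty)\times\R^3\to[0,\infty)$ of a homogeneous plasma,
\begin{equation}\label{eq:LB}
\partial_tF=\nabla\cdot\int_{\R^3}\mathbf B(v,v-v_*;F)\,\big\{F(v_*)\nabla F(v)-F(v)\nabla F(v_*)\big\}\ud v_* .
\end{equation}
For the \textbf{Coulomb interaction}, the kernel and the \textbf{dielectric function} are
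\begin{equation}\label{eq:kernel}
\mathbf B=\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\,\frac{\delta(k\cdot(v-v_*))}{|\varepsilon(k,k\cdot v)|^2}\ud k,\qquad
\varepsilon(k,k\cdot v)=1+\frac1{|k|^2}\int_{\R^3}\frac{k\cdot\nabla F(w)}{k\cdot(v-w)-i0}\ud w .
\end{equation}
The cutoff $k_0\in(0,\infty)$, which removes close encounters, is part of the model and is arbitrary here. There is no cutoff at small $k$.

The Landau equation is what remains of \eqref{eq:LB} when $\varepsilon$ is replaced by $1$ and a second cutoff is imposed. The factor $|\varepsilon|^{-2}$ describes screening and the exchange of plasma waves, and it changes the mathematical problem. It is a nonlocal, nonlinear function of $\nabla F$, and it is unbounded even at a Maxwellian, where Strain \cite{Str} showed that $\mathbf B$ grows like a Gaussian in some directions.

In their work on weakly collisional plasmas, Chaturvedi, Luk and Nguyen \cite[Section~1.3]{CLN} list this operator among the open directions and regard even a nonlinear result near equilibrium as out of reach in the Coulomb case. The nonlinear theory of Duerinckx--Winter \cite{DW} and Jung--Nguyen \cite{JN} concerns regular kernels, and its global results are for small perturbations of Maxwellians. We know of no earlier unconditional global result for large data, for any interaction potential.

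We solve the large data problem in the isotropic class. This is a natural class for a global theory, because \eqref{eq:kernel} presupposes that $F$ is linearly stable for the Vlasov--Poisson system, and in three dimensions every positive isotropic distribution is stable \cite{Pen,MV}.

\begin{theorem}\label{thm:intro}
Let $F_0$ be a bounded radial probability density with finite sixth moment, such that $\int_{|w|\ge|v|}F_0\ud w\le K\jap v^3F_0(v)$ for some $K$. Then \eqref{eq:LB}--\eqref{eq:kernel} has a global solution with data $F_0$, which is positive and smooth in $v$ for $t>0$. As $t\to\infty$ it converges in $L^1(\jap v^2\ud v)$ to the Maxwellian with the same mass and energy.
\end{theorem}

Theorem~\ref{t.main} gives the precise statement, including uniqueness for regular data. Neither the data nor $k_0$ are subject to a smallness or largeness condition, and $F_0$ need not be monotone. For comparison, global regularity for the Landau--Coulomb equation was open even for radial data until the work of Guillen--Silvestre \cite{GS}. Their argument depends on the kernel being a fixed function of $v-v_*$. Ours relies on the dependence of the kernel on $F$.

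\subsection{Idea of the proof}

\subsubsection{Preliminaries}
Let $r=|v|$ and $s=r^2/2$. For radial $F$ the equation becomes
\[
r\,\partial_tF=\partial_s(A\,\partial_sF+BF),\qquad A(r)=\int_0^rT\ud B,\qquad T=\frac1F\int_s^\infty F\ud s' ,
\]
where $\mathrm dB$ is a positive measure determined by $\varepsilon$. One may think of $T(u)$ as the temperature of the fluctuations with phase velocity $u$. There are three dangers. The density may concentrate. It may become so small somewhere that $T$ and $A$ blow up. Finally, a large $A$ may push energy to infinite velocities as $t\to\infty$.

\subsubsection{Screening prevents concentration}
The imaginary part of $|k|^2\varepsilon$ at phase velocity $u$ is a multiple of $uF(u)$. So collisions weaken exactly where $F$ is large. As a result the friction force is bounded by a constant depending only on $k_0$, and all $L^p$ norms with $p<\infty$ grow at most exponentially.

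\subsubsection{A maximum principle}
Let $M(r)$ be the mass outside the ball of radius $r$, up to a factor $4\pi$. When $M/F$ first touches a barrier from below, the terms in its equation combine so that the growth of the barrier is \emph{linear} in its size. This bounds $T$ on every finite time interval, and the equation becomes locally uniformly parabolic.

\subsubsection{A moment bound without ellipticity bounds}
The bounds just described deteriorate too fast to be of use as $t\to\infty$. We turn instead to the functional $\int M^2/F\ud v$, which controls the sixth moment. Its derivative is given by an exact formula, in which every phase velocity with a large value of $T$ contributes with a favorable sign. Only the conservation laws are then needed to obtain
\[
\int|v|^6F(t)\ud v\ls(t\log t)^{4/3}.
\]

\subsubsection{Relaxation}
Energy carried by speeds $1\ll r\le R$ costs at least $R^{-3}$ times as much entropy dissipation. The moment bound confines the energy to $R^3\ls t\log t$. Since $\int^\infty\mathrm dt/(t\log t)$ diverges, no energy can be lost along a suitable sequence of times. To pass to all times we use a truncated entropy, which does not see a possible concentration of vanishing mass at the origin.

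\subsection{Related works}

\subsubsection{The Lenard--Balescu equation}
The linearized Coulomb operator was studied by Merchant--Liboff \cite{ML} and Strain \cite{Str}. The function $J$ below and its explicit evaluation appear in \cite{Str}, as does the logarithm in the diffusion coefficient at a Maxwellian. For smooth potentials, Duerinckx--Winter \cite{DW} proved global well-posedness near equilibrium and local well-posedness for stable data, and they made systematic use of Radon transforms. They identify the possible degeneracy of $\varepsilon$ as the additional obstacle to a global theory. Jung--Nguyen \cite{JN} treat regular kernels in a periodic box. See \cite{CGMT} for numerical methods.

\subsubsection{The homogeneous Landau equation}
Besides \cite{GS}, the closest work is that of Gualdani--Guillen \cite{GG}, who apply barrier arguments to radial solutions and to their mass function in order to obtain upper bounds. Our barrier concerns the ratio of tail mass to density and yields a lower bound. The idea of playing slowly growing a priori bounds against entropy dissipation is due to Toscani--Villani \cite{TV}. See also \cite{CCL} for strong convergence with soft potentials and \cite{CDH} for the Landau--Coulomb equation.

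\subsubsection{Weakly collisional plasmas}
With the Landau operator, Maxwellians are stable under Sobolev perturbations of size $\nu^{1/3}$, where $\nu$ is the collision frequency \cite{CLN}, and under Gevrey perturbations of size independent of $\nu$ \cite{BZZ}. Zhao--Zi \cite{ZZ} address the sharpness of the Sobolev threshold.

\subsection{Discussions}
Our theorem concerns homogeneous, isotropic plasmas. It does not give the analogue of the theorem of \cite{CLN} for the spatially inhomogeneous Lenard--Balescu equation. It also does not decide whether a stable anisotropic distribution can become unstable in finite time. Within the isotropic class we obtain no rate of convergence and no bound on $\|F(t)\|_{L^\infty}$ that is uniform in time, and we prove uniqueness only for regular data.

\subsection{Outline of the paper}
Section~\ref{sec:notation} derives the radial equation, and Section~\ref{sec:statement} states the main theorem. Section~\ref{sec:operator} contains the estimates for the collision operator. Sections~\ref{sec:local} and~\ref{sec:global} prove local and global existence for regular data. Sections~\ref{sec:moment} and~\ref{sec:entropy} contain the moment and entropy estimates. The proof is completed in Section~\ref{sec:together}.

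\section{Notation}\label{sec:notation}

\subsection{Reformulation for radial functions}
Write $k=|k|\omega$, and let $\bar F(\omega,u)$ be the integral of $F$ over the plane $\{\omega\cdot v=u\}$. Then
\[
\varepsilon=1+\frac{\Psi(\omega,\omega\cdot v)}{|k|^2},\qquad \Psi(\omega,u)=\int_\R\frac{\partial_w\bar F(\omega,w)}{u-w-i0}\ud w .
\]
Put $\kappa=k_0^2$ and
\begin{equation}\label{eq:J}
J(z)=\int_0^{k_0}\frac{|k|^3\ud|k|}{\big||k|^2+z\big|^2}=\frac12\int_0^\kappa\frac{\xi\ud\xi}{|\xi+z|^2},\qquad z\in\mathbb C\setminus(-\infty,0].
\end{equation}
Integrating in $|k|$ and $v_*$ turns \eqref{eq:LB} into
\begin{equation}\label{eq:LB2}
\partial_tF=\nabla\cdot\int_{\mathbb S^2}\omega\,\Big[J(\Psi)\big(\bar F\,\omega\cdot\nabla F(v)-F(v)\,\partial_u\bar F\big)\Big]_{u=\omega\cdot v}\ud\omega ,
\end{equation}
and we take \eqref{eq:LB2} as the meaning of the equation.

Now let $F$ be radial and positive. We identify $F$ with its profile, an even function on $\R$. \textbf{All radial functions are regarded as functions of the radius.} We write
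\[
f_s=r^{-1}\partial_rf,\qquad \int_u^\infty f\ud s=\int_u^\infty f(r)\,r\ud r ,
\]
so the limits of an integral in $\mathrm ds$ are radii. Define
\begin{equation}\label{eq:defs}
\Phi(u)=\int_u^\infty F\ud s,\qquad M(u)=\int_u^\infty rF\ud s,\qquad T=\frac\Phi F .
\end{equation}
Then $\bar F=2\pi\Phi$ and $\partial_u\bar F=-2\pi uF$. Hence
\begin{equation}\label{eq:Psi}
\Psi=\Cau[wF],\qquad \Cau[f](u):=-2\pi\int_\R\frac{f(w)}{u-w-i0}\ud w,\qquad \operatorname{Im}\Psi(u)=-2\pi^2uF(u).
\end{equation}
Let $\rho=\int_{\R^3}F$. The identity $u\,\Cau[f]=\Cau[wf]-2\pi\int_\R f$ and the evenness of $F$ give
\begin{equation}\label{eq:Psi.id}
\Psi=\Psi(0)+u\,\Cau[F],\qquad u\Psi=\Cau[w^2F],\qquad u^3\Psi=-\rho u+\Cau[w^4F],
\end{equation}
with $\Psi(0)=2\pi\int_\R F\ud w>0$. In particular $\Psi$ avoids $(-\infty,0]$, and $J(u):=J(\Psi(u))$ is a finite even function. Set
\begin{equation}\label{eq:AB}
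A(r)=8\pi^2\int_0^ru^2J\Phi\ud u,\qquad B(r)=8\pi^2\int_0^ru^2JF\ud u .
\end{equation}
Thus
\begin{equation}\label{eq:dAdB}
\mathrm dA=T\ud B,\qquad \mathrm dB=4u\,J\,|\operatorname{Im}\Psi|\ud u .
\end{equation}
The image of $\mathrm d\omega$ under $\omega\mapsto u=\omega\cdot v$ is $2\pi r^{-1}\mathrm du$ on $(-r,r)$. So \eqref{eq:LB2} takes the two equivalent forms
\begin{align}
\partial_tF&=\nabla\cdot(a\nabla F+bF),& a&=\frac A{r^3},\quad b=\frac{B\,v}{r^3},\label{eq:div}\\
r\,\partial_tF&=\Fl_s,& \Fl&=AF_s+BF.\label{eq:1d}
\end{align}

\subsection{Notations}
We write $\jap v=(1+|v|^2)^{1/2}$, and $\mathbb B_R$ for the ball of radius $R$ about the origin. All constants may depend on $k_0$.

\textbf{Entropy and dissipation.} For $r\ge u>0$ let
\begin{equation}\label{eq:D}
Y_u=\frac{F_s}F+\frac1{T(u)},\qquad \Delta(u)=\int_u^\infty FY_u^2\ud s,\qquad D(F)=\int_0^\infty\Delta\ud A ,
\end{equation}
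and let $H(F)=\int_0^\infty F\log F\;r\ud s$. If $\Delta(u)<\infty$, then the definition of $T$ gives
\begin{equation}\label{eq:meanzero}
\int_u^\infty FY_u\ud s=0 .
\end{equation}
Note also that $\Fl(r)=\int_0^rF(r)Y_u(r)\ud A(u)$.

\textbf{The class $\mathcal K$.} For $K\ge1$, $\mathcal K=\mathcal K(K)$ is the set of positive radial $C^1$ probability densities with $\int|v|^2F\le K$ and $\int F\log F\le K$.

\textbf{Reference tails.} The symbol $\m$ denotes one of the functions
\[
e^{-\theta\jap v^\gamma}\quad(\theta>0,\ 0<\gamma\le2),\qquad\qquad \jap v^{-m}\quad(m>9;\text{ in this case }\gamma:=0).
\]
In all cases $-\nabla\log\m=Uv$, where $U$ is a positive multiple of $\jap v^{\gamma-2}$, and
\begin{equation}\label{eq:mtails}
\int_u^\infty\m\ud s\asymp\jap u^{2-\gamma}\m(u),\qquad \int_u^\infty r\,\m\ud s\asymp\jap u^{3-\gamma}\m(u).
\end{equation}

\textbf{H\"older norms.} Define a length $\ell(v)\le1$ by $\ell^2=\jap v^{-1-\gamma}$ if $\gamma<2$, and $\ell^2=\jap v^{-3}\log(1+\jap v)$ if $\gamma=2$. For non-integer $\sigma>0$ put
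\[
\|h\|_\sigma=\sup_{v_0}\big\|h\big(v_0+\ell(v_0)\,\cdot\big)\big\|_{C^\sigma(\mathbb B_1)} .
\]
We use the same definition on $\R$. A radial function and its profile have equivalent norms. Since $\ell\,U|v|\ls1$, both $\m$ and $\ell$ are comparable to constants on each ball of radius $O(\ell)$, and so are their rescaled derivatives from above.

\textbf{Regular solutions.} A radial solution $F=\m h$ on $[0,t_*)$ is \emph{$\m$-regular} if, on each compact subinterval of $[0,t_*)$, $h$ has a positive lower bound and $\|h\|_{5/2}+\|\partial_th\|_{1/2}$ is bounded.

\section{Statement of the main theorem}\label{sec:statement}

\begin{theorem}\label{t.main}
Let $k_0>0$. Let $F_0$ be a bounded radial probability density on $\R^3$ with $\int|v|^6F_0<\infty$ and
\begin{equation}\label{eq:nogap}
\int_{|w|\ge|v|}F_0(w)\ud w\le K\jap v^3F_0(v)\qquad\text{for some $K$ and almost every $v$.}
\end{equation}
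Then there is a radial $F\in C([0,\infty);L^1(\R^3))$ with $F(0)=F_0$ which, for $t>0$, is positive, $C^1$ in $t$, $C^\infty$ in $v$, and solves \eqref{eq:LB2} classically. It has the following properties, with $C$ depending only on $F_0$ and $k_0$.
\begin{enumerate}
\item (Conservation laws and $H$-theorem) Mass and energy are conserved, and $\int F\log F$ is nonincreasing.
\item (No concentration in finite time) $\|F(t)\|_{L^p}\le e^{Cpt}\|F_0\|_{L^p}$ for $1<p<\infty$.
\item (Moment bound) $\int|v|^6F(t)\ud v\le C\big(1+t\log(2+t)\big)^{4/3}$.
\item (Relaxation) If $\mu$ is the centered Maxwellian with the mass and energy of $F_0$, then
\[
\lim_{t\to\infty}\int_{\R^3}\jap v^2\,|F(t,v)-\mu(v)|\ud v=0 .
\]
\end{enumerate}
If moreover $F_0=\m h_0$ with $h_0\in C^3_b(\R^3)$ and $\inf h_0>0$, then $F$ can be taken $\m$-regular on $[0,\infty)$, and it is the only $\m$-regular solution with data $F_0$.
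\end{theorem}

\begin{remark}[Admissible data]
Condition \eqref{eq:nogap} holds for every $F_0$ comparable to some $\m$. This includes all radial data lying between two multiples of one Maxwellian, of any temperature. It also holds for all bounded, compactly supported, radially nonincreasing data, such as the normalized indicator function of a ball.
\end{remark}

\begin{remark}[The role of \eqref{eq:nogap}]
If $F$ vanishes on an interval of speeds, then $\Psi$ is real there, and $J$ is infinite wherever $\Psi\in[-\kappa,0]$. When there is mass beyond such an interval, the operator itself may be undefined. Condition \eqref{eq:nogap} is a quantitative exclusion of such gaps.
\end{remark}

\begin{remark}[Normalization]
Multiplying $F$ by a constant amounts to changing $k_0$ and the unit of time. So there is no loss of generality in assuming mass one.
\end{remark}

\section{The collision operator}\label{sec:operator}

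\subsection{Basic properties}

\begin{lemma}\label{lem:J}
Let $z=x+iy\notin(-\infty,0]$.
\begin{enumerate}
\item $J(z)\ge\frac14\kappa^2(\kappa+|z|)^{-2}$. If $x>0$, then $J(z)\le\frac14\kappa^2x^{-2}$.
\item $|y|J(z)\le\frac\pi2\kappa$ and $y^2J(z)\le\frac14\kappa^2$.
\item $|y|J(z)\ls|x_0|+|z-x_0|^{1/2}$ for every $x_0\in\R$.
\item If $0<|y|\le-x\le\kappa/2$, then $|y|J(z)\ge\frac14|x|$, and
\begin{equation}\label{eq:Jexplicit}
J(z)=\frac{\pi|x|}{2|y|}+\frac12\log\frac{|\kappa+z|}{|z|}-\frac{|x|}{2|y|}\Big(\arctan\frac{|y|}{\kappa+x}+\arctan\frac{|y|}{|x|}\Big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from \eqref{eq:J} and $\int_\R|y|\,|\xi+z|^{-2}\ud\xi=\pi$. For (3), use $\xi\le|x|+|\xi+x|$ to get
\[
|y|J\le\frac\pi2|x|+\frac12|y|^{1/2}\int_0^\kappa|\xi+x|^{-1/2}\ud\xi\ls|x|+|y|^{1/2}.
\]
Together with (2), this gives $|y|J\ls|x_0|+\min(1,|x-x_0|)+|y|^{1/2}$. The lower bound in (4) comes from the range $|x|\le\xi\le|x|+|y|$. Formula \eqref{eq:Jexplicit} is obtained by writing $\xi=(\xi+x)-x$ and integrating.
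\end{proof}

\subsection{Bounds from the conserved quantities}
We use that $\Cau$ is bounded on $L^2(\R)$, is of weak type $(1,1)$, and preserves local H\"older regularity \cite{Gra}. The weak type bound implies Kolmogorov's inequality $\int_I|\Cau f|^{1/2}\ls|I|^{1/2}\|f\|_{L^1}^{1/2}$.

The class $\mathcal K$ is tight and equi-integrable, because $\int F|\log F|$ is bounded on it. We may therefore fix $r_0\in(0,\frac14)$ and $R_0$, depending only on $K$, such that
\begin{equation}\label{eq:r0}
\int_{4r_0\le|v|\le R_0}F\ud v\ge\frac12\qquad\text{for all }F\in\mathcal K .
\end{equation}
In particular $\Phi\gtrsim1$ and $M\gtrsim1$ on $[0,4r_0]$.

\begin{lemma}\label{lem:static}
The following hold uniformly for $F\in\mathcal K$.
\begin{enumerate}
\item $B_s\ls1$, $|b|\ls1$, $0\le\nabla\cdot b=8\pi^2JF\ls r^{-1}$, and $\int_0^\infty F\ud B\ls1$.
\item $|b|^2/a\ls1/\Phi$.
\item $B(2R)-B(R)\ls1$ for $R\ge1$. Consequently $B(r)\ls\log(2+r)$.
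\item There is $R_1$ such that $B(2R)-B(R)\gtrsim1$ for $R\ge R_1$.
\item $A(2\delta)-A(\delta)\ge c_\delta>0$ for $0<\delta\le r_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:J}(2) and \eqref{eq:Psi}, we have $uJF\ls1$ and $u^2JF^2\ls\min(1,uF)$. This gives (1). By Cauchy--Schwarz,
\[
B(r)^2\le8\pi^2A(r)\int_0^r\frac{u^2JF^2}{\Phi}\ud u\ls\frac{rA(r)}{\Phi(r)},
\]
which is (2).

By \eqref{eq:Psi.id}, $\Psi=-u^{-2}+u^{-3}g$, where $g=\Cau[w^4F]$ and $\|w^4F\|_{L^1(\R)}\ls1$. Lemma~\ref{lem:J}(3) with $x_0=-u^{-2}$ and Kolmogorov's inequality give
\[
B(2R)-B(R)\ls\int_R^{2R}\big(u^{-1}+u^{-1/2}|g|^{1/2}\big)\ud u\ls1 .
\]
This is (3). Next, $|g|\le u/2$ on $[R,2R]$ outside a set of measure $O(1/R)$. At such points $|u^2\Psi+1|\le\frac12$, so for large $R$ Lemma~\ref{lem:J}(4) gives $J|\operatorname{Im}\Psi|\ge u^{-2}/8$. This proves (4).

Finally, $u\Psi=\Cau[w^2F]$ and the weak type bound show that $|\Psi|\ls\delta^{-2}$ on at least half of $[\delta,2\delta]$. Part (5) follows from Lemma~\ref{lem:J}(1) and $\Phi\gtrsim1$.
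\end{proof}

\subsection{H\"older estimates for the coefficients}
Let $\mathcal U_{\sigma,\Lambda}$ be the convex set of radial functions $h$ with $\|h\|_\sigma\le\Lambda$ and $h\ge1/\Lambda$.

\begin{lemma}\label{lem:holder}
Let $\sigma>0$ be a non-integer and $F=\m h$. The maps $h\mapsto a/\ell^2$ and $h\mapsto b/\ell$ are bounded and Lipschitz on $\mathcal U_{\sigma,\Lambda}$, with the norm $\|\cdot\|_\sigma$ on both sides. Moreover $a\gtrsim\ell^2$ on $\mathcal U_{\sigma,\Lambda}$.
\end{lemma}

\begin{proof}
Call a function of $h$ \emph{good} if it is bounded and Lipschitz in this sense. Products of good functions are good. So is the composition of a good function with a function that is smooth near the closure of its range.

The linear maps $h\mapsto\Cau[w^jF]$, $j=1,4$, are good. To see this near a point $u_0$, split $F$ with a cutoff at distance $2\ell(u_0)$ from $u_0$. The near part is handled by the H\"older estimate for $\Cau$ after rescaling. The far part and its rescaled derivatives are bounded by
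\[
C\|h\|_{L^\infty}\int_{|w-u_0|\ge2\ell(u_0)}\frac{\jap w^{-5}}{|w-u_0|}\ud w\ls\|h\|_{L^\infty}.
\]

On any bounded interval, $\Psi$ takes values in a fixed compact subset of $\mathbb C\setminus(-\infty,0]$. Indeed $\operatorname{Re}\Psi\gtrsim1$ near $u=0$, and $|\operatorname{Im}\Psi|\gtrsim1$ elsewhere in the interval. For large $u$, \eqref{eq:Psi.id} gives $u^2\Psi=-\rho+O(1/u)$ with $\rho\asymp1$. Then \eqref{eq:Jexplicit} yields
\[
u^3JF=-\frac{u^2\operatorname{Re}\Psi}{4\pi}+u^3F\,\big(\log u+J_1(u^2\Psi,u^{-2})\big),
\]
where $J_1$ is smooth on the relevant range. Hence $\jap u^3JF$ is good and bounded below.

By \eqref{eq:mtails} and $\partial_u\Phi=-u\m h$, the function $\Phi/(\jap u^{2-\gamma}\m)$ is good and bounded below. So the same holds for $T/\jap u^{2-\gamma}$. Now
\[
a(r)=8\pi^2\int_0^1\lambda^2(T\,JF)(\lambda r)\ud\lambda,\qquad b(v)=8\pi^2v\int_0^1\lambda^2(JF)(\lambda r)\ud\lambda .
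\]
These formulas give $a\asymp\ell^2$ and $|b|\ls\jap r^{-2}\log(2+r)\ls\ell$, and they give the H\"older bounds on bounded sets. For $r\ge1$, the H\"older bounds follow by differentiating \eqref{eq:AB} once.
\end{proof}

\section{Local existence}\label{sec:local}

\subsection{Linear parabolic estimates}
We use three standard facts about uniformly parabolic equations on $(0,\tau)\times\mathbb B_2$ whose coefficients are bounded and measurable. The constants depend only on the stated bounds and on the geometry.
\begin{enumerate}
\item[(P1)] Solutions of equations in divergence form are locally bounded in terms of their $L^2$ norm, up to $t=0$ if the initial value is bounded. They satisfy interior H\"older estimates and, if nonnegative, the Harnack inequality \cite[Chapter~VI]{Lie}.
\item[(P2)] If the coefficients of an equation in divergence form are bounded in $L^\infty_tC^\sigma_v$, with $\sigma>0$ a non-integer, then bounded solutions obey interior estimates in $L^\infty_tC^{\sigma+1}_v$ \cite{DZ,Lie92}.
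\item[(P3)] For an equation in non-divergence form with coefficients bounded in $L^\infty_tC^{1/2}_v$ and source $S$, and for $\tau\le1$, one has \cite{Lie92,Lor}
\[
\|f\|_{L^\infty_tC^{5/2}(\mathbb B_1)}\ls\|f\|_{L^\infty}+\|f(0)\|_{C^{5/2}(\mathbb B_2)}+\|S\|_{L^\infty_tC^{1/2}(\mathbb B_2)} .
\]
\end{enumerate}

\subsection{Construction of regular solutions}
For $F=\m h$, equation \eqref{eq:div} reads
\begin{equation}\label{eq:h}
\partial_th=(\nabla-Uv)\cdot\big(a\nabla h+(b-aUv)h\big).
\end{equation}
In the variable $(v-v_0)/\ell(v_0)$, its coefficients are products of $a/\ell^2$, $b/\ell$, $\ell Uv$ and fixed smooth functions with bounded derivatives.

\begin{proposition}\label{prop:local}
For each $\Lambda$ there is $\tau>0$ such that every $h_0\in\mathcal U_{5/2,\Lambda}$ gives rise to an $\m$-regular solution on $[0,\tau]$. Regular solutions are determined by their data, and are smooth in $v$ for $t>0$.
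\end{proposition}

\begin{proof}
Given $\tilde h:[0,\tau]\to\mathcal U_{3/2,\Lambda'}$, continuous in $\|\cdot\|_{3/2}$, solve \eqref{eq:h} with data $h_0$ and with $a,b$ computed from $\tilde h$. Here $\Lambda'$ is a large multiple of $\Lambda$. By Lemma~\ref{lem:holder}, the rescaled equation is uniformly parabolic and has $C^{1/2}$ coefficients in non-divergence form, uniformly in $v_0$. The maximum principle and (P3) provide a unique bounded solution, obtained by exhausting $\R^3$ with balls. It is radial, and
\[
\|h\|_{5/2}+\|\partial_th\|_{1/2}\le C(\Lambda).
\]
Interpolation gives $\|h(t)-h_0\|_{3/2}\ls\tau^{1/2}$. So $h(t)\in\mathcal U_{3/2,\Lambda'}$ if $\tau$ is small.

The difference of two such solutions vanishes initially. It solves a linear equation whose source is $O(\|\tilde h_1-\tilde h_2\|_{3/2})$ in $\|\cdot\|_{1/2}$. The same estimates give
\[
\sup_t\|h_1-h_2\|_{3/2}\ls\tau^{1/2}\sup_t\|\tilde h_1-\tilde h_2\|_{3/2}.
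\]
Existence and uniqueness follow. Alternating between Lemma~\ref{lem:holder} and (P2) gives smoothness.
\end{proof}

\subsection{Conservation laws and entropy}
A regular solution satisfies $F\asymp\m$, $|\partial_tF|\ls\m$ and $|\nabla F|\ls\m/\ell$, locally uniformly in time. Since $m>9$ in the polynomial case, these bounds justify all the differentiations and integrations by parts below, including those of Section~\ref{sec:moment}.

By \eqref{eq:1d} and Fubini's theorem,
\begin{equation}\label{eq:weak}
\int_0^\infty\varphi\,\partial_tF\;r\ud s=-\int_0^\infty\Big(\int_u^\infty\varphi_s\,FY_u\ud s\Big)\ud A(u).
\end{equation}
Taking $\varphi=1$, $\varphi=r^2/2$ and $\varphi=\log F$, and using \eqref{eq:meanzero}, we find that mass and energy are conserved and that
\begin{equation}\label{eq:Htheorem}
\frac{\mathrm d}{\mathrm dt}H(F)=-D(F).
\end{equation}

\section{Global existence of regular solutions}\label{sec:global}

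Let $F$ be an $\m$-regular solution of mass one on $[0,t_*)$, with $t_*<\infty$. Choose $K\ge1$ such that
\begin{equation}\label{eq:K}
\|F_0\|_{L^\infty}+\int|v|^6F_0\ud v+\sup_r\frac{M(0,r)}{\jap r^{3-\gamma}F_0(r)}\le K .
\end{equation}
Then $F(t)\in\mathcal K(K)$ for all $t$. \textbf{In Lemmas~\ref{lem:Lp}--\ref{lem:elliptic}, constants depend on the data only through $K$.} Except in Lemma~\ref{lem:Lp}, they may also depend on $t_*$.

\subsection{$L^p$ estimates}

\begin{lemma}\label{lem:Lp}
$\|F(t)\|_{L^p}\le e^{Cpt}\|F_0\|_{L^p}$ for $1<p<\infty$.
\end{lemma}

\begin{proof}
Let $0\le\zeta\le1$ be a radial cutoff equal to $1$ on $\mathbb B_{r_0}$ and supported in $\mathbb B_{2r_0}$. Split $b=\zeta b+(1-\zeta)b$ in \eqref{eq:div}. Apply Young's inequality to the first part and integrate the second by parts:
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int F^p&=-p(p-1)\int F^{p-2}\big(a|\nabla F|^2+F\,b\cdot\nabla F\big)\\
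&\le p(p-1)\int\frac{\zeta^2|b|^2}{4a}F^p+(p-1)\int F^p\,\nabla\cdot\big((1-\zeta)b\big).
\end{align*}
By Lemma~\ref{lem:static}(1),(2) and \eqref{eq:r0}, the right side is at most $Cp^2\int F^p$.
\end{proof}

Take $p=2$ and $p=8$, and use H\"older's inequality near the origin. This gives
\begin{equation}\label{eq:Lp.cons}
\Phi(0)\ls1,\qquad \Psi(0)\asymp1,\qquad \int_\R F^2\ud w\ls1 .
\end{equation}

\subsection{The maximum principle}

\begin{lemma}\label{lem:max}
On $[0,t_*)$ we have $M\ls\jap r^{7/2-\gamma}F$ and $T\ls\jap r^{5/2-\gamma}$.
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing function $\varrho(r)$ that vanishes for $r\le1$ and equals $r^{7/2-\gamma}$ for $r\ge2$. Let
\[
\Xi(t,r)=\tau(t)+\lambda(t)\varrho(r),\qquad \dot\lambda=C_1\lambda,\qquad \dot\tau=C_1(\lambda\tau+\lambda^9),
\]
with $\lambda(0)=1$ and $C_1$ to be chosen. Both functions are finite for all times. By \eqref{eq:K} we can choose $\tau(0)\ge1$, depending only on $K$, so that $Z:=M-\Xi F$ is negative at $t=0$. We claim that $Z$ stays negative.

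Suppose it does not. By \eqref{eq:mtails}, $M/F=O(r^{3-\gamma})$ as $r\to\infty$, locally uniformly in time. So there is a first time at which $Z$ vanishes at some finite radius $r$. At this time $Z\le0$ everywhere, and $\partial_tZ\ge0$ at $r$.

If $r=0$, then $\partial_tM=0$ and $\Delta_vM=0$ there, so $\Delta_vF\ge0$. By \eqref{eq:div}, $\partial_tF\ge0$, and thus $\partial_tZ<0$. Hence $r>0$.

\textbf{The equation at the touching point.} We have
\[
M_s=-rF,\qquad \partial_tM=-AF_s-BF,\qquad r\,\partial_tF=AF_{ss}+BF_s+B_s(TF_s+F).
\]
The conditions $Z_s=0$ and $Z_{ss}\le0$ give
\[
\Xi F_s=-(r+\Xi_s)F,\qquad -\Xi F_{ss}\le rF_s+2\Xi_sF_s+(r^{-1}+\Xi_{ss})F .
\]
In particular $F_s<0$, so the term $2\Xi_sF_s$ can be dropped. Since $T\le M/(rF)=\Xi/r$, we also have $TF_s+F\ge-\Xi_sF/r$. Substitute these into
\[
\partial_tZ=-AF_s-BF-\frac\Xi r\big(AF_{ss}+BF_s+B_s(TF_s+F)\big)-F\,\partial_t\Xi .
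\]
The terms $AF_s$ and $BF$ cancel, and what remains is
\begin{equation}\label{eq:touch}
\frac{\partial_tZ}F\le\frac A{r^2}+\frac{A\,\Xi_{ss}}r+\frac{B\,\Xi_s}r+\frac{B_s\,\Xi\,\Xi_s}{r^2}-\partial_t\Xi .
\end{equation}

\textbf{Estimates for the coefficients.} At the touching time,
\begin{equation}\label{eq:TXi}
T(u)\le\frac{\Phi(u)}{M(u)}\,\Xi(u)\ls\frac{\Xi(u)}{\jap u}\qquad\text{for all }u\ge0 .
\end{equation}
For $u\le r_0$ this uses \eqref{eq:r0} and \eqref{eq:Lp.cons}, and for $u\ge r_0$ it uses $u\Phi\le M$. Since $\mathrm dB\ls u\ud u$ and $\Xi$ is nondecreasing, we get $B\ls r^2$ and $A\ls\Xi r^2/\jap r$. Furthermore,
\[
|\Xi_{ss}|+r^{-2}\Xi_s\ls\lambda\jap r^{-1/2},\qquad r\,\Xi_s\ls\lambda(1+\varrho).
\]
The first four terms on the right of \eqref{eq:touch} are therefore bounded by
\[
C\big(\lambda\tau+\lambda\varrho+\lambda^2\varrho\jap r^{-1/2}\big)\le C'\big(\lambda\tau+\lambda\varrho+\lambda^9\big),
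\]
as one sees by separating the cases $\jap r\ge\lambda^2$ and $\jap r\le\lambda^2$. The constant $C'$ does not depend on $C_1$. Choosing $C_1>C'$ gives $\partial_tZ<0$, a contradiction. Thus $Z<0$, and \eqref{eq:TXi} holds for all $t<t_*$.
\end{proof}

\subsection{Local ellipticity}

\begin{lemma}\label{lem:elliptic}
We have $F\gtrsim1$ on $[0,t_*)\times\mathbb B_{4r_0}$. For each $R$, we have $c_R\le a\le C_R$ and $F\le C_R$ on $[0,t_*)\times\mathbb B_R$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:max} and \eqref{eq:r0}. By \eqref{eq:Psi.id} and \eqref{eq:Lp.cons},
\[
\Psi=\Psi(0)+ug,\qquad \Psi(0)\asymp1,\qquad \|g\|_{L^2(\R)}\ls1 .
\]
Let $r\le4r_0$. On at least half of $[r/2,r]$ we have $|g|\ls r^{-1/2}$, hence $|\Psi|\ls1$ and $J\gtrsim1$. So $A(r)\gtrsim r^3$.

For the upper bound, let $u\le4r_0$. If $|ug|\le\Psi(0)/2$, then $J\ls1$ by Lemma~\ref{lem:J}(1). Otherwise $J\ls(uF)^{-1}\ls u^{-1}\ls u|g|^2$. Therefore $\int_0^rJ\ud u\ls r$ and $A(r)\ls r^3$.

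For $r\ge4r_0$, use that $A$ is nondecreasing and that $\mathrm dA=T\ud B$, together with Lemma~\ref{lem:max}. This proves the bounds for $a$. Since $b$ is bounded, the upper bound for $F$ follows from (P1) and Lemma~\ref{lem:Lp}.
\end{proof}

\subsection{Continuation}

\begin{proposition}\label{prop:global}
Let $F_0=\m h_0$ have mass one, with $h_0\in\mathcal U_{5/2,\Lambda}$ for some $\Lambda$. Then the $\m$-regular solution is global.
\end{proposition}

\begin{proof}
Suppose that the maximal time $t_*$ is finite. In this proof constants may depend on $h_0$ and $\m$.

In non-divergence form, the zeroth order coefficient of \eqref{eq:h} is
\[
V=(\nabla-Uv)\cdot(b-aUv)=8\pi^2JF\,(1-UT)-\frac{A\,\partial_rU}{r^2}-\frac{U(B-UA)}r .
\]
Let $r\ge r_0$. Lemmas~\ref{lem:static} and~\ref{lem:max} give $JF\ls r^{-1}$, $UT\ls r^{1/2}$ and $B\ls\log(2+r)$. Summing over dyadic intervals, they also give $A\ls r^{5/2-\gamma}$. Hence $|V|\ls1$ for $r\ge r_0$.

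On $\overline{\mathbb B}_{r_0}$ we have $h\asymp1$ by Lemma~\ref{lem:elliptic}. On each compact time interval, $h$ and the other coefficients are bounded. So the maximum principle applies outside this ball, and it gives
\[
h\asymp1\qquad\text{on }[0,t_*)\times\R^3 .
\]
By \eqref{eq:mtails} it follows that $T\asymp\jap r^{2-\gamma}$. Lemma~\ref{lem:static}(3),(4) and Lemma~\ref{lem:elliptic} now yield $a\asymp\ell^2$ and $|b|\ls\ell$.

After rescaling, \eqref{eq:h} is thus uniformly parabolic with bounded coefficients, uniformly in $v_0$ and in $t<t_*$. By (P1), $\|h(t)\|_\sigma$ is bounded on $[t_*/2,t_*)$ for some $\sigma>0$. Repeated use of Lemma~\ref{lem:holder} and (P2) bounds $\|h(t)\|_{5/2}$ as $t\uparrow t_*$. Proposition~\ref{prop:local} then extends the solution beyond $t_*$, a contradiction.
\end{proof}

\section{The moment bound}\label{sec:moment}

From now on constants are independent of time. Define
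\[
\Theta=\frac MF,\qquad \mathcal G(F)=\frac12\int_0^\infty\frac{M^2}F\;r\ud s,\qquad m_j(u)=\int_u^\infty r^jF\ud s .
\]
Thus $m_0=\Phi$ and $m_1=M$.

\begin{lemma}\label{lem:Gid}
For a regular solution,
\begin{equation}\label{eq:Gid}
\frac{\mathrm d\mathcal G}{\mathrm dt}=\int_0^\infty T(u)\Big(m_2(u)-\int_u^\infty F\Theta_s^2\ud s\Big)\ud B(u)-\int_0^\infty M\Theta\ud B .
\end{equation}
\end{lemma}

\begin{proof}
Using $\partial_tM=-\Fl$ and $r\partial_tF=\Fl_s$, we compute
\[
\frac{\mathrm d\mathcal G}{\mathrm dt}=\int_0^\infty\Big(-r\Theta\Fl-\frac12\Theta^2\Fl_s\Big)\ud s=\int_0^\infty\Theta(\Theta_s-r)(AF_s+BF)\ud s .
\]
Differentiating $M=\Theta F$ gives $\Theta F_s=-(r+\Theta_s)F$ and $(M\Theta)_s=M(\Theta_s-r)$. The right side therefore equals
\[
\int_0^\infty AF(r^2-\Theta_s^2)\ud s+\int_0^\infty B\,(M\Theta)_s\ud s .
\]
Insert $A=\int T\ud B$ in the first integral, and integrate the second by parts.
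\end{proof}

The next lemma shows that the bracket in \eqref{eq:Gid} is negative whenever $T(u)$ is too large.

\begin{lemma}\label{lem:Gkey}
Fix $u>0$. If $\int_u^\infty F\Theta_s^2\ud s\le m_2(u)$, then $T(u)\le9\,m_2(u)/m_0(u)$.
\end{lemma}

\begin{proof}
We write $m_j$ for $m_j(u)$. Define $\bar r>u$ by $\int_u^{\bar r}F\ud s=m_0/2$. Then
\[
\int_u^{\bar r}rF\ud s\le\frac{\bar r\,m_0}2\le M(\bar r).
\]
Consequently $\bar r\le2m_1/m_0$, and $M\ge m_1/2$ on $[u,\bar r]$.

Let $\Theta_*$ be the minimum of $\Theta$ on $[u,\bar r]$. Since $m_0/2=\int_u^{\bar r}M\Theta^{-1}\ud s\le m_1\bar r^2/(2\Theta_*)$ and $m_1^2\le m_0m_2$, we have
\[
\Theta_*\le\frac{\bar r^2m_1}{m_0}\le\frac{\bar r^2m_2}{m_1}.
\]
On the other hand $F\Theta_s^2=4M\big((\sqrt\Theta)_s\big)^2$. The hypothesis and Cauchy--Schwarz give
\[
m_2\ge2m_1\int_u^{\bar r}\big((\sqrt\Theta)_s\big)^2\ud s\ge\frac{4m_1}{\bar r^2}\Big(\sqrt{\Theta(u)}-\sqrt{\Theta_*}\Big)^2 .
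\]
Hence $\Theta(u)\le\frac94\bar r^2m_2/m_1$. Finally,
\[
T(u)=\frac{m_0}{m_1}\,\Theta(u)\le\frac94\,\frac{\bar r^2m_0m_2}{m_1^2}\le\frac{9\,m_2}{m_0}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:moment}
A regular solution of mass one with data satisfying \eqref{eq:K} obeys
\begin{equation}\label{eq:moment}
\int|v|^6F(t)\ud v\le C_K\big(1+t\log(2+t)\big)^{4/3}.
\end{equation}
\end{proposition}

\begin{proof}
By Fubini's theorem and Cauchy--Schwarz,
\[
\frac16\int_0^\infty r^8F\ud r=\int_0^\infty r^5M\ud r\le(2\mathcal G)^{1/2}\Big(\int_0^\infty r^8F\ud r\Big)^{1/2}.
\]
So $\int|v|^6F\ls\mathcal G$. Also $\mathcal G(F_0)\le C_K$ by \eqref{eq:K}.

By Lemma~\ref{lem:Gkey}, the first integrand in \eqref{eq:Gid} is at most $9m_2^2/m_0\le9m_4$. Using Lemma~\ref{lem:static}(3), we obtain
\[
\frac{\mathrm d\mathcal G}{\mathrm dt}\le9\int_0^\infty m_4\ud B=9\int_0^\infty B\,r^4F\ud s\ls\int_{\R^3}|v|^3\log(2+|v|)\,F\ud v .
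\]
Let $y=100+\mathcal G$. Bound the last integral by the energy for $|v|\le y^{1/4}$, and by the sixth moment for $|v|\ge y^{1/4}$. The result is $\dot y\ls y^{1/4}\log y$. Hence $y^{3/4}/\log y\ls1+t$, which implies \eqref{eq:moment}.
\end{proof}

\section{Entropy dissipation}\label{sec:entropy}

The two lemmas of this section concern functions in $\mathcal K$ and do not involve the evolution. We start from a representation formula. Let $\Delta(u)<\infty$. By definition,
\begin{equation}\label{eq:ode}
2(\sqrt F)_s+\frac{\sqrt F}{T(u)}=\sqrt F\,Y_u .
\end{equation}
Solve this linear equation in $s$, starting from $r=u$, and apply Young's convolution inequality. For $r\ge u$ we get
\begin{equation}\label{eq:rep}
\begin{gathered}
\sqrt F=\sqrt{G_u}+\eta_u,\qquad G_u(r)=F(u)\,e^{-(r^2-u^2)/(2T(u))},\\
\int_u^\infty\eta_u^2\ud s\le T(u)^2\Delta(u),\qquad \sup\eta_u^2\le\tfrac14T(u)\Delta(u).
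\end{gathered}
\end{equation}
Note that $\int_u^\infty G_u\ud s=\Phi(u)$.

\subsection{Densities with small dissipation}

\begin{lemma}\label{lem:small}
There is $L_0=L_0(K)$ with the following property. Let $F_n\in\mathcal K$ with $D(F_n)\to0$. Then a subsequence converges to a centered Maxwellian $\mu_\infty\le L_0$ of mass one, in $L^1$ and uniformly on $\{|v|\ge\delta\}$ for each $\delta>0$. Moreover, for all large $n$ and all $1\le R\le R'$,
\begin{equation}\label{eq:annulus}
\int_{R\le|v|\le R'}|v|^2F_n\ud v\le C_K\big(e^{-R}+R'^{\,3}D(F_n)\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\delta\le r_0$. By Lemma~\ref{lem:static}(5) there is $u=u_n\in[\delta,2\delta]$ with $\Delta(u)\le C_\delta D(F_n)$. We have $c\le\Phi(u)\le C_\delta$. We claim that $c_\delta\le T(u)\le C_\delta$ for large $n$.

Let $\|\cdot\|$ be the norm of $L^2(\mathrm ds)$ on $\{r\ge4r_0\}$. By \eqref{eq:r0},
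\[
1\ls\sup_{r\ge4r_0}F_n\le2\,\|\sqrt{F_n}\|\,\|(\sqrt{F_n})_s\|\ls\|(\sqrt{F_n})_s\| .
\]
By \eqref{eq:ode} the right side is at most $\sqrt{\Delta(u)}+\sqrt{\Phi(u)}/T(u)$. This bounds $T(u)$ from above. Next, \eqref{eq:r0} and \eqref{eq:rep} give
\[
1\ls\|\sqrt{F_n}\|^2\le2\Phi(u)\,e^{-6r_0^2/T(u)}+2T(u)^2\Delta(u),
\]
which bounds $T(u)$ from below.

Since $F_n(u)=\Phi(u)/T(u)$, the Gaussians $G_u$ lie in a compact family of nonzero Gaussians, and $\eta_u\to0$ uniformly. A diagonal argument in $\delta$ gives uniform convergence away from the origin to a single Gaussian $\mu_\infty$. Tightness and equi-integrability give convergence in $L^1$. Thus $\mu_\infty$ has mass one and satisfies \eqref{eq:r0}, which bounds its maximum in terms of $K$.

For \eqref{eq:annulus}, take $\delta=r_0$ and use $F_n\le2G_u+2\eta_u^2$ and $|v|^2\ud v=4\pi r^3\ud s$.
\end{proof}

\subsection{A truncated entropy}
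Put $L=2L_0$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,L]$ and to $0$ on $[2L,\infty)$. Define a convex function $\beta$ by $\beta(f)=f\log f$ for $f\le L$ and $\beta''(f)=\chi(f)/f$ for all $f>0$. Let
\[
H_L(F)=\int_0^\infty\beta(F)\;r\ud s,\qquad e(u)=\int_u^\infty\chi(F)\,FY_u\ud s .
\]

\begin{lemma}\label{lem:trunc}
There is $C_*=C_*(K)$ such that $\int_0^\infty|e|\ud B\le C_*D(F)$ for all $F\in\mathcal K$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $|e(u)|^2\le\Delta(u)\Phi(u)=T(u)\Delta(u)\,F(u)$. So Lemma~\ref{lem:static}(1) gives $\int|e|\ud B\ls D(F)^{1/2}$. This proves the lemma whenever $D(F)$ is bounded below.

If $F\le L$ on $[u,\infty)$ and $\Delta(u)<\infty$, then $e(u)=0$ by \eqref{eq:meanzero}. We claim that there is $\delta_0=\delta_0(K)>0$ such that
\begin{equation}\label{eq:claim}
D(F)\le\delta_0\quad\text{and}\quad\sup_{r\ge u}F>L\qquad\Longrightarrow\qquad T(u)^2\Delta(u)\ge\delta_0 .
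\end{equation}
Assume this for the moment. Since $\int_0^\infty\chi(F)F\ud s\le L+1$, at the points $u$ covered by \eqref{eq:claim} we have
\[
|e(u)|\ls\Delta(u)^{1/2}\le\delta_0^{-1/2}\,T(u)\Delta(u).
\]
Integrating against $\mathrm dB$ finishes the proof.

Suppose that \eqref{eq:claim} fails for every $\delta_0$. Then there are $F_n\in\mathcal K$ and $u_n>0$ such that
\[
D(F_n)\to0,\qquad \sup_{r\ge u_n}F_n>L,\qquad T(u_n)^2\Delta(u_n)\to0 .
\]
Pass to the subsequence given by Lemma~\ref{lem:small}. Since $\mu_\infty\le L/2$, uniform convergence away from the origin forces $u_n\to0$.

By \eqref{eq:rep}, $\sqrt{G_{u_n}}\to\sqrt{\mu_\infty}$ in $L^2([1,2])$. All these functions have logarithms that are affine in $r^2$. So their parameters converge: $T(u_n)$ tends to the temperature of $\mu_\infty$, and $F_n(u_n)\to\mu_\infty(0)$. It follows that $T(u_n)\Delta(u_n)\to0$. The last bound in \eqref{eq:rep} then gives $\sup_{r\ge u_n}F_n\to\mu_\infty(0)\le L/2$, a contradiction.
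\end{proof}

Let $F$ be a regular solution with values in $\mathcal K$. Take $\varphi=\beta'(F)$ in \eqref{eq:weak} and use $F_s/F=Y_u-1/T(u)$. This gives
\[
\frac{\mathrm d}{\mathrm dt}H_L(F)=-\int_0^\infty\Big(\int_u^\infty\chi(F)FY_u^2\ud s\Big)\ud A(u)+\int_0^\infty e\ud B\le C_*D(F).
\]
In view of \eqref{eq:Htheorem},
\begin{equation}\label{eq:mono}
t\mapsto H_L(F(t))+C_*H(F(t))\quad\text{is nonincreasing.}
\end{equation}
Also, $H$ is bounded below on $\mathcal K$, so
\begin{equation}\label{eq:Dint}
\int_0^\infty D(F(t))\ud t\le C_K .
\end{equation}

\section{Putting everything together}\label{sec:together}

\subsection{Regular data}
Let $F_0=\m h_0$ be as in the last statement of Theorem~\ref{t.main}. Since $\ell\le1$, we have $\|h_0\|_{5/2}<\infty$. Propositions~\ref{prop:local} and~\ref{prop:global} give a unique global $\m$-regular solution. It satisfies (1)--(3) by Section~\ref{sec:local}, Lemma~\ref{lem:Lp} and Proposition~\ref{prop:moment}. It also satisfies \eqref{eq:mono} and \eqref{eq:Dint}.

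\subsection{General data}
Let $F_0$ be as in Theorem~\ref{t.main}, and take $\m=\jap v^{-10}$. We approximate $F_0$ by regular data, keeping \eqref{eq:K} uniform.
\begin{itemize}
\item Replace $F_0$ by $\min(F_0,n\m)+\m/n$. Condition \eqref{eq:nogap} holds for $\m$, and it is stable under minima, sums and multiplication by constants.
\item Average over the dilations $v\mapsto\lambda v$ against a smooth probability density supported in $|\lambda-1|\le\epsilon_n$. The result $G$ is comparable to $\m$ and smooth away from the origin, with $(r\partial_r)^jG=O(\m)$ for all $j$. The constant in \eqref{eq:nogap} changes by a bounded factor.
\item Use a cutoff to interpolate, inside $\mathbb B_{2\epsilon_n}$, between $G$ and the constant $\sup G$. This only increases $G$, which is already bounded below there by \eqref{eq:nogap}. Finally, normalize the mass.
\end{itemize}
If $\epsilon_n\to0$ fast enough, the resulting regular data $F_0^n$ converge to $F_0$ in $L^1(\jap v^6\ud v)$. They satisfy \eqref{eq:K}, with $\gamma=0$, for one value of $K$. Let $F^n$ be the corresponding global solutions.

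By Lemmas~\ref{lem:static} and~\ref{lem:elliptic}, the equations \eqref{eq:div} for $F^n$ are uniformly parabolic with bounded drift on bounded subsets of $[0,\infty)\times\R^3$, uniformly in $n$. By (P1) and the lower bound on $\mathbb B_{4r_0}$, the $F^n$ are uniformly H\"older continuous and uniformly positive on compact subsets of $\{t>0\}$.

On such sets $\Psi^n$ stays in a compact subset of $\mathbb C\setminus(-\infty,0]$. It has the same local H\"older regularity in velocity as $F^n$, because distant velocities contribute a smooth term controlled by the mass. The same is then true of $a^n$ and $b^n$. By (P2) and the equation, all $v$-derivatives of $F^n$ and of $\partial_tF^n$ are locally bounded in $\{t>0\}$.

A subsequence therefore converges, with all its $v$-derivatives and locally uniformly in $\{t>0\}$, to a positive function $F$. By \eqref{eq:moment}, $F^n(t)\to F(t)$ in $L^1(\jap v^2\ud v)$. So the coefficients converge, and $F$ is a classical solution for $t>0$.

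The standard energy estimate for \eqref{eq:div} bounds $F^n$ in $L^2_tH^1_{\rm loc}$ and $\partial_tF^n$ in $L^2_tH^{-1}_{\rm loc}$, up to $t=0$. Hence $F\in C([0,\infty);L^2_{\rm loc})$ with $F(0)=F_0$. Tightness gives continuity in $L^1$.

By Lemma~\ref{lem:Lp} and the energy bound, $H(F^n(t))\to H(F(t))$ and $H_L(F^n(t))\to H_L(F(t))$ for every $t\ge0$. Thus (1)--(3) and \eqref{eq:mono} pass to the limit. So does \eqref{eq:Dint}, by Fatou's lemma.

\subsection{Relaxation}
It remains to prove (4). We use only (1), (3), \eqref{eq:mono} and \eqref{eq:Dint}.

Since $\int_2^\infty\mathrm dt/(t\log t)=\infty$, the bound \eqref{eq:Dint} provides times $t_n\to\infty$ with
\[
D(F(t_n))\;t_n\log t_n\to0 .
\]
By Lemma~\ref{lem:small} we may assume that $F(t_n)\to\mu_\infty$ in $L^1$. Fix $N\ge1$ and put $R'=N(t_n\log t_n)^{1/3}$. Use \eqref{eq:annulus} for $|v|\le R'$ and the moment bound (3) for $|v|\ge R'$. For each $R\ge1$ this gives
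\[
\limsup_{n\to\infty}\int_{|v|\ge R}|v|^2F(t_n)\ud v\ls e^{-R}+N^{-4}.
\]
As $N$ and $R$ are arbitrary, no energy is lost in the limit. Hence $\mu_\infty=\mu$, and in particular $\mu\le L$.

The function $\beta$ grows linearly at infinity, and
\[
|\beta(F)|\ls\jap vF+e^{-|v|/2}.
\]
So $H_L$ is bounded on $\mathcal K$, and $H_L(F(t_n))\to H_L(\mu)$. Both $H$ and $H_L+C_*H$ are monotone and bounded along the solution. Therefore $H_L(F(t))$ has a limit as $t\to\infty$, and this limit is $H_L(\mu)$.

Now $\beta'(\mu)=1+\log\mu$ is a linear combination of $1$ and $|v|^2$. By the conservation laws,
\[
4\pi\big(H_L(F)-H_L(\mu)\big)=\int\big(\beta(F)-\beta(\mu)-\beta'(\mu)(F-\mu)\big)\ud v\ge\int\frac{(\mu-F)_+^2}{2\mu}\ud v .
\]
Here we used that $\beta$ is convex and that $\beta''(f)\ge1/\mu$ for $f\le\mu$. By the conservation laws again and Cauchy--Schwarz,
\[
\int\jap v^2|F(t)-\mu|\ud v=2\int\jap v^2(\mu-F(t))_+\ud v\ls\big(H_L(F(t))-H_L(\mu)\big)^{1/2}\longrightarrow0 .
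\]
This proves (4), and with it Theorems~\ref{t.main} and~\ref{thm:intro}.\qed

\end{document}
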